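\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Bin}{\mathrm{Bin}}

\title{Optimal Semi-Streaming Approximation Ratios for\\ Submodular $b$-Matching in Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well a one-pass semi-streaming algorithm can approximate $b$-matching in $k$-uniform hypergraphs. When all capacities equal $b$, the optimal ratio is $\Theta(b(k^{1/b}-1))$ for all $k\ge2$ and $b\ge1$, and it is
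\[(1+o(1))\cdot b\,(k^{1/b}-1)\]
as soon as $b$ grows faster than $\log\log k$. For example, it is $\Theta(k)$ for $b=1$, $\Theta(\sqrt k)$ for $b=2$, and $(1+o(1))\ln k$ for $b\gg\log k$. If the vertices of each edge have capacities $b_1,\dots,b_k$, the same statements hold for the root $\lambda$ of $\sum_i(1+\lambda/b_i)^{-b_i}=1$.

The upper bound is attained in polynomial time for every non-negative submodular function, even under an extra matroid constraint. The previous semi-streaming ratios for this problem were linear in $k$ for all capacities. The lower bounds are unconditional. They hold for the cardinality objective, against randomized algorithms with unbounded computation.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a $k$-uniform hypergraph on $n$ vertices, in which every vertex $v$ has an integer \emph{capacity} $b_v\ge1$. A set $M\subseteq E$ is a \emph{$b$-matching} if each vertex $v$ lies in at most $b_v$ of its edges. We want a $b$-matching that maximizes a function $f:2^E\to\mathbb R_{\ge0}$, given by a value oracle. We write $f(e\mid A)=f(A\cup\{e\})-f(A)$ and assume that $f$ is \emph{submodular}: $f(e\mid A)\ge f(e\mid B)$ whenever $A\subseteq B$ and $e\notin B$. The function is \emph{monotone} if all these marginal values are non-negative. Weight and cardinality are special cases.

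The solution may also have to be independent in a \emph{$k'$-matchoid}. This is a family of matroids $\mathcal M_i$ on ground sets $E_i\subseteq E$, with every edge in at most $k'$ of the sets $E_i$. A set $M$ is independent in it if each $M\cap E_i$ is independent in $\mathcal M_i$. A single matroid is the case $k'=1$, and $k'=0$ means no extra constraint.

In the semi-streaming model~\cite{FKMSZ} the edges arrive once, in adversarial order, and the memory is nearly linear in the number of vertices and the size of a solution. An algorithm has \emph{ratio} $\alpha$ if its output satisfies $\E[f(M)]\ge\OPT/\alpha$ on every input.

For graphs, the best possible ratios are now known exactly or nearly so. With linear objectives, ratio $2+\eps$ was obtained for matchings by Paz and Schwartzman~\cite{PS} and for $b$-matchings by Huang and Sellier~\cite{HS}. Assadi, Jiang and Xiang~\cite{AJX1,AJX2} proved that $2$ cannot be beaten. With monotone submodular objectives, the ratio $3+2\sqrt2$ of~\cite{LW,HS} was recently lowered to $3.916$ on simple graphs, and $3.869$ was shown to be a lower bound~\cite{HMMY}.

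Much less is known for hypergraphs. Results on matchoids~\cite{CK,CGQ,FKK} give ratio $O(k+k')$. Huang and Sellier~\cite{HS} reduced the constants. Under one extra matroid they obtain $k+1+\eps$ for linear functions and $k+O(\sqrt k)$ for submodular functions, and under a matchoid they obtain $\frac83k+\frac{64}9k'+O(1)$. None of these ratios improves when the capacities grow. Offline, by contrast, ratio $O(k^{1/b})$ is possible for monotone functions if all capacities are at least $b$~\cite{BKNS}.

On the negative side, Feldman, Norouzi-Fard, Svensson and Zenklusen~\cite{FNSZ} showed for unit capacities that a ratio $\alpha\le k/(32\ln k)$ requires memory $\Omega(e^{k/(8\alpha)}/k^2)$. For fixed $k$ this is a constant, so it does not restrict semi-streaming algorithms. We are not aware of an earlier semi-streaming lower bound, for fixed $k$, that grows with $k$.

\subsection{Our Contribution}

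We find the optimal ratio as a function of the edge size and the capacities. The \emph{profile} of an edge is the multiset $\bb=(b_1,\dots,b_k)$ of the capacities of its vertices. Let $\lambda(\bb)\ge0$ be the unique solution of
\begin{equation}\label{eq:lambda}
\sum_{i=1}^k\Bigl(1+\frac{\lambda}{b_i}\Bigr)^{-b_i}=1 .
\end{equation}
Each term is decreasing in $b_i$ and is at least $e^{-\lambda}$, so $\ln k\le\lambda(\bb)\le k-1$. If every $b_i$ equals $b$, then $\lambda(\bb)=\rho(k,b)$, where
\[\rho(x,b)=b\,(x^{1/b}-1).\]

\begin{theorem}\label{thm:upper}
Suppose that we are given $\lambda$ and $b_{\min}$ such that every edge has a profile with $\lambda(\bb)\le\lambda$ and every capacity is at least $b_{\min}$. Let $0<\eps<1/3$ and $\gamma=\lambda+2\eps^{-2}(1+\lambda/b_{\min})$. There is a one-pass polynomial-time algorithm that maximizes a non-negative submodular function over the $b$-matchings independent in a $k'$-matchoid, with ratio
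\[\frac{(1+\eps)\gamma+(k'+1)/\eps}{1-3\eps}.\]
It stores its current solution, one independent set of each matroid, two variables per vertex and $O(k)$ variables per stored edge. For monotone functions it is deterministic.
\end{theorem}

The proof is in Section~\ref{sec:upper}. With $\eps=1/4$ the ratio is $O(1+\lambda+k')$. If $k'$ is fixed and $\lambda,b_{\min}\to\infty$, the choice $\eps=\min\{\lambda,b_{\min}\}^{-1/3}$ gives $(1+o(1))\lambda$.

For the lower bounds we fix a profile $\bb$ and let $n$ grow. The inputs are simple hypergraphs whose edges all have profile $\bb$. The objective is cardinality, and there is no matchoid. We call $\alpha$ a \emph{lower bound for $\bb$} if for every $\alpha'<\alpha$ there is $c>0$ such that the following holds for infinitely many $n$. Every randomized one-pass algorithm with $n^{1+c/\log\log n}$ bits of memory has an $n$-vertex input on which, with probability tending to $1$, it fails to output a $b$-matching of size at least $\OPT/\alpha'$. In particular, no semi-streaming algorithm has a ratio below $\alpha$.

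\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(i)] There is an absolute constant $c_0>0$ such that $c_0\lambda(\bb)$ is a lower bound for every profile $\bb$.
\item[(ii)] If $k\to\infty$ and $\min_ib_i/\ln\ln k\to\infty$, then $(1-o(1))\lambda(\bb)$ is a lower bound for $\bb$.
\end{enumerate}
\end{theorem}

Sections~\ref{sec:hide}--\ref{sec:profiles} prove this theorem. For equal capacities the two results read as follows.

\begin{corollary}
The optimal one-pass semi-streaming ratio for $b$-matching in $k$-uniform hypergraphs with capacities $b$ is $\Theta(\rho(k,b))$ for all $k\ge2$ and $b\ge1$. It is $(1+o(1))\rho(k,b)$ if $k\to\infty$ and $b/\ln\ln k\to\infty$. Both statements hold for cardinality, linear, monotone submodular and non-negative submodular objectives, with or without an extra matroid.
\end{corollary}

Thus the ratios of~\cite{HS} have the right order of growth when $b=1$, and for no larger $b$. In the range of part~(ii), weights, submodularity and a matroid together cost only a factor $1+o(1)$, whereas on graphs submodularity alone nearly doubles the ratio. The term $k'$ in Theorem~\ref{thm:upper} is also needed. Indeed, a vertex of capacity one is a matroid of rank one, so part~(i) gives a lower bound $\Omega(k')$.

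Our results are asymptotic in $k$, and they leave two questions open. They do not narrow the gap between $3.869$ and $3.916$ for graphs; for small $k$ the constants of~\cite{HS,HMMY} are better than ours. They also do not give the leading constant when the capacities are $O(\log\log k)$.

\subsection{Our Technique}

Each vertex carries a price, which is multiplied by at least $1+\gamma/b_v$ whenever an incident edge is accepted. Such prices are classical in online packing~\cite{AAP,BGN,BN}. Tr\"obst and Udwani~\cite{TU} use exponential prices to reach $(1+o(1))\ln k$ for fractional online hypergraph matching. We combine the prices with a first-in first-out rule: a vertex keeps only its last $b_v$ accepted edges. When an edge is pushed out of $v$, its contribution to the price of $v$ has been multiplied by $(1+\gamma/b_v)^{b_v}$. A very small contribution is therefore enough to pay for the loss. Equation~\eqref{eq:lambda} says, up to a slack factor, that an edge can afford these contributions at all of its vertices at once. Matroids are handled by the exchange rule of~\cite{CK,CGQ}, and non-monotone functions by subsampling as in~\cite{FKK}.

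The lower bounds are the main part of the paper. The stream has several rounds, and in each round a random key selects one class of \emph{special} edges among many classes. Later rounds avoid the special edges but run into the other edges, which we call \emph{decoys}. This pattern comes from the lower bounds for graphs~\cite{GKK,Kap,AJX1}, and we use the same Ruzsa--Szemer\'edi geometry~\cite{FLNRRS}. On graphs, the decoys are bounded by a small vertex cover. Here they are instead sent into gadgets of constant size, in which any large set of decoys overloads some vertex.

We use two gadgets. The first is explicit, has one vertex for each set of at most $b+1$ rounds, and loses a constant factor. The second is random, and extends the instance of~\cite{FNSZ} to capacities. In it, a vertex is retired as soon as a special edge uses it, so it lives for a geometric time. An algorithm that collects a $1/\lambda$ fraction of the optimum then saturates a vertex with probability about $(1+\lambda/b)^{-b}$. This is the term in~\eqref{eq:lambda}, and it explains why the two bounds meet.

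\section{Matchoid-constrained Submodular $b$-Matching}\label{sec:upper}

\subsection{Description of the Algorithm}

Let $\lambda,\eps,\gamma$ be as in Theorem~\ref{thm:upper}. For each vertex $v$ put
\[K_v=(1+\gamma/b_v)^{b_v},\qquad \theta_v=\frac{2}{\eps K_v}.\]
Algorithm~\ref{alg} maintains a solution $M$, a price $y_v$ for each vertex, and an independent set $I_i$ for each matroid. An arriving edge receives a weight $w(e)$, which never changes afterwards. Edges that are loops of some matroid are ignored. The parameter $p$ equals $1$ for monotone functions and $\eps$ otherwise.

\begin{algorithm}[h]
\caption{One pass for matchoid-constrained submodular $b$-matching}\label{alg}
\begin{algorithmic}[1]
\State $M\gets\emptyset$; $y_v\gets0$ for all $v$; $I_i\gets\emptyset$ for all $i$
\For{each edge $e$ of the stream}
  \State $w(e)\gets f(e\mid M)$
  \For{$i$ with $e\in E_i$}
    \If{$I_i\cup\{e\}$ is independent} $t_i(e)\gets0$
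    \Else{} let $x_i$ be a lightest edge other than $e$ in its circuit, and $t_i(e)\gets w(x_i)$
    \EndIf
  \EndFor
  \If{$w(e)\le\sum_{v\in e}y_v+\eps^{-1}\sum_{i:\,e\in E_i}t_i(e)$} \emph{reject} $e$ and continue
  \EndIf
  \State with probability $1-p$, \emph{skip} $e$ and continue
  \State \emph{accept} $e$: $M\gets M\cup\{e\}$
  \For{$v\in e$}
    \State $y_v\gets y_v+(\gamma/b_v)\,(y_v+\theta_v w(e))$\label{line:price}
    \State remove from $M$ any edge at $v$ that is not among the last $b_v$ accepted at $v$\label{line:fifo}
  \EndFor
  \For{$i$ with $e\in E_i$}
    \State $I_i\gets I_i\cup\{e\}$; if this creates a circuit, remove $x_i$ from $I_i$ and from $M$\label{line:matroid}
  \EndFor
\EndFor
\State \Return $M$
\end{algorithmic}
\end{algorithm}

For Line~\ref{line:fifo} it suffices to count the accepted edges at each vertex, and to record with each edge of $M$ the $k$ counts at its acceptance. This gives the memory bound of Theorem~\ref{thm:upper}. Appendix~\ref{app} deals with the precision of the prices. After each iteration, Line~\ref{line:fifo} ensures that $M$ is a $b$-matching, and $M\cap E_i\subseteq I_i$ for all $i$. Hence $M$ is feasible.

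\subsection{Analysis for Monotone Functions}

Let $S$ be the set of all accepted edges and let $W=w(S)$. Accepted edges have positive weight. Let $O$ be an optimal solution. Unless stated otherwise, $M$, $y_v$ and $I_i$ denote final values. The lemmas of this subsection do not use monotonicity, and they hold for every outcome of the coins.

\begin{lemma}\label{lem:prices}
We have $\sum_vb_vy_v\le(1+\eps)\gamma W$.
\end{lemma}

\begin{proof}
By Bernoulli's inequality and the choice of $\gamma$,
\[\frac{K_v}{(1+\lambda/b_v)^{b_v}}=\Bigl(1+\frac{\gamma-\lambda}{b_v+\lambda}\Bigr)^{b_v}\ge1+\frac{\gamma-\lambda}{1+\lambda/b_v}\ge\frac2{\eps^2}.\]
Hence $\sum_{v\in e}\theta_v\le\eps\sum_{v\in e}(1+\lambda/b_v)^{-b_v}\le\eps$ for every edge $e$. Just before $e$ is accepted, its prices sum to less than $w(e)$. So its acceptance raises $\sum_vb_vy_v$ by $\gamma\sum_{v\in e}(y_v+\theta_vw(e))\le(1+\eps)\gamma w(e)$.
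\end{proof}

\begin{lemma}\label{lem:kept}
We have $w(M)\ge(1-2\eps)W$.
\end{lemma}

\begin{proof}
For $e\in S$ and $v\in e$, let $n_v(e)$ be the number of edges at $v$ accepted after $e$. Unrolling Line~\ref{line:price} gives
\[b_vy_v=\gamma\theta_v\sum_{e\in S:\,v\in e}w(e)\,(1+\gamma/b_v)^{n_v(e)}.\]
Let $X_v$ be the set of edges $e\in S$ at $v$ with $n_v(e)\ge b_v$. Then $b_vy_v\ge\gamma\theta_vK_v\,w(X_v)=(2\gamma/\eps)\,w(X_v)$. By Lemma~\ref{lem:prices}, the edges removed in Line~\ref{line:fifo} weigh at most $\sum_vw(X_v)\le\frac\eps2(1+\eps)W\le\eps W$ in total.

The edges removed in Line~\ref{line:matroid} when $e$ is accepted weigh at most $\sum_it_i(e)\le\eps w(e)$. Over all $e\in S$ this is at most $\eps W$.
\end{proof}

\begin{lemma}\label{lem:rejected}
The set $R$ of rejected edges of $O$ satisfies $w(R)\le\bigl((1+\eps)\gamma+k'/\eps\bigr)W$.
\end{lemma}

\begin{proof}
Prices never decrease, and $R$ is a $b$-matching. The rejection test therefore gives
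\[w(R)\le\sum_vb_vy_v+\frac1\eps\sum_i\sum_{o\in R\cap E_i}t_i(o).\]
Fix $i$ and $\tau\ge0$, and let $I_i^\tau$ consist of the edges of $I_i$ with weight above $\tau$. The span of $I_i^\tau$ never shrinks during the pass. Indeed, when $x_i$ is removed, every other edge of the circuit, including the new one, weighs at least $w(x_i)$, and these edges span $x_i$.

If $t_i(o)>\tau$, then $I_i^\tau$ spans $o$ when $o$ arrives, and hence also at the end. Since $R\cap E_i$ is independent, at most $|I_i^\tau|$ of its edges have $t_i(o)>\tau$. Integrating over $\tau$ yields $\sum_{o\in R\cap E_i}t_i(o)\le w(I_i)$. Finally $\sum_iw(I_i)\le k'W$, and Lemma~\ref{lem:prices} bounds the prices.
\end{proof}

\begin{lemma}\label{lem:f}
We have $f(M)\ge f(\emptyset)+w(M)$ and $f(S\cup O)\le f(\emptyset)+W+w(O\setminus S)$.
\end{lemma}

\begin{proof}
Let $M_e$ be the solution held when $e$ arrives, so that $w(e)=f(e\mid M_e)$. It contains all edges of the final $M$ that precede $e$, and it consists of edges of $S$ that precede $e$. Expanding $f(M)$ and $f(S)$ in arrival order, submodularity gives $f(M)\ge f(\emptyset)+w(M)$ and $f(S)\le f(\emptyset)+W$. Likewise $f(o\mid S)\le w(o)$ for each $o\in O\setminus S$.
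\end{proof}

For a monotone function we have $p=1$, so $O\setminus S=R$ and $f(O)\le f(S\cup O)$. Lemmas~\ref{lem:kept}--\ref{lem:f} then give the ratio $(1+(1+\eps)\gamma+k'/\eps)/(1-2\eps)$. This is at most the ratio in Theorem~\ref{thm:upper}.

\subsection{Analysis for Non-Monotone Functions}

Now $p=\eps$. We need the following result of Buchbinder, Feldman, Naor and Schwartz.

\begin{lemma}[{\cite[Lemma 2.2]{BFNS}}]\label{lem:bfns}
If $g$ is non-negative and submodular, and a random set $S$ contains each element with probability at most $p$, then $\E[g(S)]\ge(1-p)g(\emptyset)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
An edge that is not rejected has positive weight, and this weight is fixed before its coin is tossed. So the expected total weight of the skipped edges is $\frac{1-p}p\E[W]$. Each edge of $O\setminus S$ is rejected or skipped. With $C=(1+\eps)\gamma+(k'+1)/\eps$, Lemmas~\ref{lem:kept}--\ref{lem:f} give
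\[\E[f(S\cup O)]\le f(\emptyset)+C\,\E[W]\le\frac C{1-2\eps}\,\E[f(M)].\]
Lemma~\ref{lem:bfns}, applied to $g(A)=f(A\cup O)$, shows that the left side is at least $(1-\eps)f(O)$. It remains to note that $(1-\eps)(1-2\eps)\ge1-3\eps$.
\end{proof}

\section{Hiding a Matching in the Stream}\label{sec:hide}

This section contains the tools shared by both lower bounds. Throughout it the profile is fixed, and asymptotic notation refers to $n\to\infty$.

\subsection{Keyed Families}

\begin{definition}\label{def:hard}
A \emph{keyed family} on $n$ vertices has $T$ rounds and independent uniform \emph{keys} $J_1,\dots,J_T\in[D]$. Round $t$ consists of $D$ \emph{classes} $E_{t,1},\dots,E_{t,D}$, each a list of $m_0$ edges. These classes are determined by $J_1,\dots,J_{t-1}$ and by a random seed that is independent of the keys. All $TDm_0$ edges are distinct. The edges of $E_{t,J_t}$ are \emph{special}, and the other edges of round $t$ are \emph{decoys}.

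A profile $\bb$ is \emph{$\alpha$-hard} if for infinitely many $n$ there is a keyed family with edges of profile $\bb$, with $T$ constant, $m_0=\Theta(n)$ and $n^{\Omega(1/\log\log n)}\le D\le n$, such that:
\begin{enumerate}
\item[(H1)] the $Tm_0$ special edges always form a $b$-matching;
\item[(H2)] with probability $1-o(1)$, no $b$-matching contains more than $Tm_0/\alpha$ decoys.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:hide}
If $\bb$ is $\alpha$-hard, then $\alpha$ is a lower bound for $\bb$.
\end{lemma}

\begin{proof}
Let $\alpha'<\alpha$, and fix $\delta>0$ with $(1-2\delta)\alpha>\alpha'$. Delete each edge of the family independently with probability $\delta$, and stream the remaining edges round by round. By (H1) and Chebyshev's inequality, $\OPT\ge(1-2\delta)Tm_0$ with probability $1-o(1)$.

Consider an algorithm with $s\le n\sqrt D$ bits of memory. Put $r=\lceil nD^{-1/4}\rceil$ and $g=\lceil D^{7/8}\rceil$. Fix a round $t$, and condition on all randomness except the key $J_t$ and the deletions in round $t$. This includes the coins of the algorithm and the deletion coins of later rounds, which we index by round, class and position. The classes $E_{t,j}$ are now fixed. The memory state $\sigma$ after round $t$ depends only on the deletions in round $t$, and the rest of the stream depends only on $J_t$. So the output is a function of $(\sigma,J_t)$.

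Let $A(\sigma,j)$ be the part of the output that lies in $E_{t,j}$ when the state is $\sigma$ and $J_t=j$. Call $j$ \emph{recovered} if, for the state $\sigma$ actually reached, $A(\sigma,j)$ has at least $r$ edges and none of them was deleted. The classes are disjoint. A union bound over the state and over a set of $g$ keys shows that $g$ or more keys are recovered with probability at most
\[2^{s}\,2^D(1-\delta)^{gr}\le2^{2n\sqrt D}\exp(-\delta nD^{5/8})=o(1).\]
The key $J_t$ is independent of the deletions, so it is recovered with probability at most $g/D+o(1)=o(1)$.

Take a union bound over the $T$ rounds. With probability $1-o(1)$, the output either contains an edge that never arrived or contains fewer than $Tr=o(n)$ special edges. By (H2), a valid output then has at most $Tm_0/\alpha+o(n)<\OPT/\alpha'$ edges. Averaging gives a fixed input on which the algorithm fails with probability $1-o(1)$.
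\end{proof}

\begin{lemma}\label{lem:pad}
If $\bb$ is $\alpha$-hard, then so is every profile obtained by adding entries to $\bb$.
\end{lemma}

\begin{proof}
For each new entry, create vertices $(t,i)\in[T]\times[m_0]$ with that capacity, and add $(t,i)$ to the $i$-th edge of every class of round $t$. Each new vertex lies in one special edge, so (H1) is preserved. Extra constraints preserve (H2), and $n$ grows by a constant factor.
\end{proof}

\subsection{Nearly Independent Directions}

The next lemma is a version, on a torus, of the construction of Fischer et al.~\cite{FLNRRS} as used in~\cite{GKK}. It provides directions that move one linear form by a full step and all the others by very little.

\begin{lemma}\label{lem:rs}
Fix an integer $N\ge2$ and $0<\eta<1$. For every large integer $w$ there are a finite abelian group $X$ with $|X|\ge w$, a number $D$ with $|X|^{\Omega(1/\log\log|X|)}\le D\le|X|$, surjective homomorphisms $\varphi_1,\dots,\varphi_D:X\to\Z_{Nw}$, and elements $u_1,\dots,u_D\in X$ such that:
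\begin{enumerate}
\item[(a)] $\varphi_j(u_j)=w$, and $\varphi_i(u_j)\in\{0,1,\dots,\lfloor\eta w\rfloor\}$ for $i\ne j$;
\item[(b)] the elements $cu_j$, for $c\in[N]$ and $j\in[D]$, are pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\lceil2/\eta\rceil$ and $D=\lfloor e^{\eta^2w/4}\rfloor$. By Hoeffding's inequality, two uniform strings in $[q]^w$ agree in more than $\eta w$ positions with probability at most $e^{-\eta^2w/2}$. So there are $D$ strings $z_1,\dots,z_D$, any two of which agree in at most $\eta w$ positions. Let $A_j=\{(i,z_j(i)):i\in[w]\}$.

Take $X=\Z_{Nw}^{[w]\times[q]}$. Let $\varphi_j(x)$ be the sum of the coordinates of $x$ in $A_j$, and let $u_j$ be the indicator vector of $A_j$. Then $\varphi_i(u_j)=|A_i\cap A_j|$, which proves (a). The vector $cu_j$ has support $A_j$ and entries $c$, which proves (b) and $D\le|X|$. Finally, $\log|X|=\Theta(w\log w)$ and $\log D=\Theta(w)$.
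\end{proof}

We identify $\Z_{Nw}$ with $\{0,\dots,Nw-1\}$. Each $\varphi_j$ takes all its values equally often.

We will also use some properties of $\rho$. The identity $\rho(x,b)=\ln x\cdot\int_0^1x^{s/b}\,ds$ shows that, for $x>1$, the function $\rho$ is increasing in $x$ and decreasing in $b$. It also gives $\ln x\le\rho(x,b)\le x-1$, and
\begin{equation}\label{eq:rho}
\rho(y,b)\ \ge\ \Bigl(\frac yx\Bigr)^{1/b}\,\frac{\ln y}{\ln x}\;\rho(x,b)\qquad\text{for }1<y\le x.
\end{equation}

\section{A Lower Bound for All Capacities}\label{sec:all}

In this section $k\ge9$ and every capacity equals $b$.

\subsection{Description of the Instance}

Let $k_1=(k-1)/2$ and $T=1+\lfloor\rho(k_1,b)/e\rfloor$. Apply Lemma~\ref{lem:rs} with $N=2$, $\eta=1/100$ and $w$ divisible by $100$. Each $x\in X$ has a \emph{left gadget} and a \emph{right gadget}. The left gadget of $x$ is \emph{free in round $t$} if $\varphi_{J_t}(x)\in[0,(1-\eta)w)$. The right gadget of $x$ is free in round $t$ if $\varphi_{J_t}(x)\in[w,(2-\eta)w)$.

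A gadget $g$ owns a vertex $v(g,P)$ for each non-empty set of rounds $P\subseteq[T]$ with $|P|\le b+1$. Its \emph{block} in round $t$ is
\[B_t(g)=\{v(g,P):\ t\in P,\ \text{and $g$ is not free in any round $t'\in P$ with $t'<t$}\}.\]
The block depends only on $J_1,\dots,J_{t-1}$. For $i\le b$ we have $\binom bi(e/b)^i\ge(e/i)^i\ge1/i!$, and therefore
\[|B_t(g)|\le\sum_{i=0}^b\frac{(T-1)^i}{i!}\le\Bigl(1+\frac{e(T-1)}b\Bigr)^b\le k_1.\]

For every $x$ with $\varphi_j(x)\in[0,(1-\eta)w)$, the class $E_{t,j}$ contains $b$ copies of the set
\[B_t(\text{left gadget of }x)\ \cup\ B_t(\text{right gadget of }x+u_j).\]
So $m_0=(1-\eta)b|X|/2$. These sets have at most $k-1$ vertices. We complete the $i$-th edge of each class of round $t$ to size $k$ with vertices from a pool of $k$ \emph{tags} reserved for the pair $(t,i)$.

The tags separate the copies. The vertices $v(g,\{t\})$ of an edge determine $t$, $x$ and $x+u_j$, and hence $j$. So all edges are distinct. Since $n=\Theta(|X|)$, the parameters are as in Definition~\ref{def:hard}.

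\subsection{Analysis}

\begin{lemma}\label{lem:h1}
The special edges form a $b$-matching.
\end{lemma}

\begin{proof}
In a given round, a gadget is used by at most $b$ special edges, because $x\mapsto x+u_{J_t}$ is injective. Both gadgets of a special edge are free in its round, because $\varphi_{J_t}(u_{J_t})=w$.

Suppose that special edges of rounds $t'<t$ use the same gadget $g$. A common vertex would have the form $v(g,P)$ with $t',t\in P$. But $g$ is free in round $t'$, so $B_t(g)$ omits that vertex. Finally, each tag lies in at most one special edge.
\end{proof}

\begin{lemma}\label{lem:h2}
Every $b$-matching contains at most $2b|X|$ decoys.
\end{lemma}

\begin{proof}
Consider a decoy of class $E_{t,j}$, built from $x$ and $x+u_j$. If its left gadget is free in round $t$, then $\varphi_{J_t}(x+u_j)\in[0,w)$ by Lemma~\ref{lem:rs}(a), so its right gadget is not free. We can thus assign every decoy to one of its gadgets that is not free in its round.

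Take any $b+1$ decoys assigned to the same gadget $g$, and let $P$ be the set of their rounds. The gadget is not free in any round of $P$, so all $b+1$ decoys contain $v(g,P)$. Hence a $b$-matching has at most $b$ decoys for each of the $2|X|$ gadgets.
\end{proof}

\begin{theorem}\label{thm:const}
For $k\ge9$ and $b\ge1$, the profile with $k$ entries equal to $b$ is $(\rho(k,b)/70)$-hard.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:h1} and~\ref{lem:h2}, the profile is $\alpha$-hard for $\alpha=Tm_0/(2b|X|)=0.99\,T/4$. We have $T\ge\rho(k/3,b)/e$. Since $k\ge9$, inequality~\eqref{eq:rho} gives $\rho(k/3,b)\ge\rho(k,b)/6$. Finally, $0.99/(24e)>1/70$.
\end{proof}

\section{A Sharp Lower Bound for Large Capacities}\label{sec:sharp}

Again every capacity equals $b$. In this section $k$ is large, and $o(1)$ denotes a quantity that tends to $0$ as $k\to\infty$, uniformly in $b$. Put
\begin{gather*}
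b_0=\min\{b,\lceil\ln^3k\rceil\},\qquad\mu=\lceil\ln^4k\rceil,\qquad\kappa=(k/\ln^{20}k)^{1/b_0},\\
m=\lfloor(\mu-1)\kappa\rfloor,\qquad T=b_0(m-\mu),\qquad L=b_0(\mu+1).
\end{gather*}
We have $\kappa-1\ge\ln(k/\ln^{20}k)/b_0\ge1/(2\ln^2k)$, so $(\mu-1)(\kappa-1)\to\infty$. Since $m-\mu$ is within $2$ of $(\mu-1)(\kappa-1)$,
\begin{equation}\label{eq:ratio}
\frac{b_0T}L=\frac{b_0(m-\mu)}{\mu+1}=(1-o(1))\,\rho(k/\ln^{20}k,\,b_0).
\end{equation}
Also $L\le2\ln^7k$ and $T\le b_0\mu\kappa\le k$.

\subsection{Description of the Gadget}

A gadget has one \emph{line} for each pair $(t,\ell)\in[T]\times\Z_k$. For each line and each \emph{coordinate} $i\in[k-2]$, draw an independent uniform \emph{slot} $\sigma_i(t,\ell)\in[m]$. The gadget also receives a sequence $a_1,\dots,a_T\in\Z_k$. The lines $(t,a_t)$ are \emph{special}, and the others are \emph{ordinary}. In coordinate $i$, the line $(t,\ell)$ contains the vertex
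\[\bigl(i,\ \sigma_i(t,\ell),\ |\{t'<t:\sigma_i(t',a_{t'})=\sigma_i(t,\ell)\}|\bigr).\]
In words, a slot receives a new vertex each time a special line has used it. So the special lines are pairwise disjoint, and the lines of round $t$ depend only on the slots and on $a_1,\dots,a_{t-1}$.

The \emph{load} of a multiset of lines is the largest number of its members that share a vertex. The gadget is \emph{bad} if some multiset of $L$ ordinary lines has load at most $b_0$, and it is \emph{good} otherwise.

\begin{lemma}\label{lem:gadget}
For every fixed sequence $a_1,\dots,a_T$, the gadget is bad with probability at most $k^{-2}$.
\end{lemma}

\begin{proof}
Fix a multiset of $L$ ordinary lines. We may assume that all multiplicities are at most $b_0$, since otherwise the load exceeds $b_0$. Single out one of its lines. The other lines have total multiplicity at least $L-b_0=b_0\mu$, and we discard copies until this total is exactly $b_0\mu$.

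Fix a coordinate $i$, and condition on the slot $z$ of the singled-out line. Let $Z$ be the total multiplicity of the other lines with slot $z$. Then $Z=\sum_jc_j\xi_j$, where the $c_j$ are positive integers with sum $b_0\mu$ and the $\xi_j$ are independent Bernoulli variables with mean $1/m$. By Jensen's inequality, replacing a term $c_j\xi_j$ by a sum of $c_j$ independent copies of $\xi_j$ cannot increase the expectation of a convex function of $Z$. Applying this to $x\mapsto(x-b_0+1)_+$ gives
\[L\cdot\Pr[Z\ge b_0]\ \ge\ \E[(Z-b_0+1)_+]\ \ge\ \Pr[\Bin(b_0\mu,1/m)=b_0].\]

Independently of $Z$, no special line has slot $z$ with probability $(1-1/m)^T$. If this happens and $Z\ge b_0$, then the vertex $(i,z,0)$ lies in more than $b_0$ members of the multiset. Since $b_0\mu+T=b_0m$, coordinate $i$ contains such a vertex with probability at least
\[q=\frac1L\binom{b_0\mu}{b_0}m^{-b_0}\Bigl(1-\frac1m\Bigr)^{b_0m-b_0}=\frac1L\cdot\frac{\binom{b_0\mu}{b_0}}{\binom{b_0m}{b_0}}\cdot\Pr[\Bin(b_0m,1/m)=b_0].\]

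The quotient of binomial coefficients is at least $((\mu-1)/m)^{b_0}\ge\kappa^{-b_0}=\ln^{20}k/k$. For the last factor, let $h(j)=j!\,e^j/j^j$. This sequence is increasing and satisfies $h(j)\le e\sqrt j$. The last factor equals $h(b_0m)/(h(b_0)h(b_0m-b_0))$, which is at least $1/(e\sqrt{b_0})$. Therefore $(k-2)q\ge\ln^{11}k$ for large $k$.

The coordinates are independent, so the multiset has load at most $b_0$ with probability at most $\exp(-\ln^{11}k)$. There are at most $(kT)^L\le\exp(4\ln^8k)$ multisets, and a union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:good}
In a good gadget, a multiset of ordinary lines with load at most $b$ has at most $(1+o(1))\,bL/b_0$ members.
\end{lemma}

\begin{proof}
For $b=b_0$ this follows from the definition. Otherwise $b_0\ge\ln^3k$. Let $\tau=(\ln k)^{-1/2}$, and sample each member independently with probability $(1-\tau)b_0/b$. Discard a sampled member if one of its vertices lies in at least $b_0$ other sampled members. What remains has load at most $b_0$, so it has fewer than $L$ members.

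At each vertex, the expected number of other sampled members is at most $(1-\tau)b_0$. By the Chernoff bound, a sampled member is discarded with probability at most $ke^{-\tau^2b_0/2}=o(1)$. So in expectation a fraction $(1-o(1))\,b_0/b$ of the multiset remains, and the bound follows.
\end{proof}

\subsection{Description of the Instance}

A single gadget has constant size, so an algorithm could store all of it. We therefore attach to each line one more vertex, which hides the choice of the special line.

Apply Lemma~\ref{lem:rs} with $N=k$ and $\eta=1/k$. Take an independent gadget for each $g\in\Gamma=X\times\Z_k$. The slots of all gadgets form the seed. For a key $j$ and $g=(x,z)$, define
\[a^j(g)=\bigl(\lfloor\varphi_j(x)/w\rfloor+z\bigr)\bmod k,\qquad\pi_j(g)=\bigl(x+(\ell+1)u_j,\ z-\ell\bigr)\ \text{ where }\ell=a^j(g).\]
Here $\ell$ is read as an integer in $\{0,\dots,k-1\}$. Gadget $g$ receives the sequence $a_t=a^{J_t}(g)$.

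Each round $t$ has its own \emph{auxiliary vertices}, indexed by $\Gamma$, and its own tags, indexed by $\Gamma\times[b]$. For each $g\in\Gamma$ and $c\in[b]$, the class $E_{t,j}$ contains the edge formed by
\begin{itemize}
\item the line $(t,a^j(g))$ of gadget $g$,
\item the auxiliary vertex $\pi_j(g)$ of round $t$, and
\item the tag $(g,c)$ of round $t$.
\end{itemize}
We call this edge \emph{copy $c$}. It has $k$ vertices. Its tag determines $t$, $g$ and $c$, and its auxiliary vertex then determines $j$ by Lemma~\ref{lem:rs}(b). So all edges are distinct. We have $m_0=b|\Gamma|$ and $n=\Theta(|X|)$.

\subsection{Analysis}

\begin{lemma}\label{lem:aux}
\begin{enumerate}
\item[(i)] Each map $\pi_j$ is injective.
\item[(ii)] If $j\ne J$ and $a^j(g)=a^J(g)$, then $a^J(\pi_j(g))\in\{0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=(x,z)$ and $\ell=a^j(g)$. Adding $(\ell+1)u_j$ to $x$ raises $\lfloor\varphi_j(x)/w\rfloor$ by $\ell+1$ modulo $k$, while $z$ drops by $\ell$. So $a^j(\pi_j(g))=\ell+1$ modulo $k$. Thus $\pi_j(g)$ determines $\ell$, and hence $g$. This proves (i).

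For $J\ne j$, the same addition raises $\varphi_J(x)$ by an amount between $0$ and $k\eta w=w$. So it raises $\lfloor\varphi_J(x)/w\rfloor$ by $0$ or $1$ modulo $k$. Hence $a^J(\pi_j(g))$ equals $a^J(g)-\ell$ or $a^J(g)-\ell+1$, which proves (ii).
\end{proof}

\begin{theorem}\label{thm:sharp}
As $k\to\infty$, uniformly in $b\ge1$, the profile with $k$ entries equal to $b$ is $\alpha$-hard for some $\alpha\ge(1-o(1))\,\rho(k/\ln^{20}k,\,b)$.
\end{theorem}

\begin{proof}
Special edges use special lines, which are pairwise disjoint. By Lemma~\ref{lem:aux}(i), the only special edges that share a vertex are the $b$ copies with the same $t$ and $g$. This proves (H1).

For (H2), the keys are independent of the slots. Given the keys, the gadgets are therefore bad independently, each with probability at most $k^{-2}$ by Lemma~\ref{lem:gadget}. With probability tending to $1$ as $n\to\infty$, at most $2|\Gamma|/k^2$ of them are bad. Assume this, and split the decoys of a $b$-matching into three groups.
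\begin{itemize}
\item \emph{Decoys on a special line.} By Lemma~\ref{lem:aux}(ii), such a decoy of round $t$ has an auxiliary vertex $g'$ with $a^{J_t}(g')\in\{0,1\}$. There are $2|\Gamma|/k$ such vertices per round. So this group has at most $2bT|\Gamma|/k$ edges.
\item \emph{Decoys on an ordinary line of a bad gadget.} A gadget has $kT$ lines, and each is used at most $b$ times. So this group also has at most $2bT|\Gamma|/k$ edges.
\item \emph{Decoys on an ordinary line of a good gadget.} By Lemma~\ref{lem:good}, this group has at most $(1+o(1))\,bL|\Gamma|/b_0$ edges.
\end{itemize}
Dividing by $Tm_0=bT|\Gamma|$, we obtain (H2) with
\[\frac1\alpha=(1+o(1))\frac L{b_0T}+\frac4k.\]
By~\eqref{eq:ratio} and $\rho(x,b_0)\le x$, the second term is negligible compared with the first. Finally, $\rho$ is decreasing in its second argument and $b_0\le b$.
\end{proof}

\section{Arbitrary Profiles}\label{sec:profiles}

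We first show that a logarithmic lower bound holds whatever the capacities are.

\begin{lemma}\label{lem:log}
Every profile with $k$ entries is $((1-o(1))\ln k)$-hard, where $o(1)$ depends only on $k$.
\end{lemma}

\begin{proof}
Let $B$ be a common multiple of $b_1,\dots,b_k$, and take the family of Section~\ref{sec:sharp} with capacity $B$. Its hardness is at least $(1-o(1))\ln(k/\ln^{20}k)=(1-o(1))\ln k$. It is $k$-partite: the parts are the $k-2$ coordinates, the auxiliary vertices and the tags.

Replace each vertex $v$ of part $i$ by $B/b_i$ vertices $(v,r)$ of capacity $b_i$. In copy $c$ of an edge, use $(v,\,c\bmod(B/b_i))$ in place of $v$. The $B$ copies of a special edge put load at most $b_i$ on each new vertex, so (H1) holds. A $b$-matching of the new family puts load at most $B$ on each original vertex, so (H2) holds too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
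By Lemma~\ref{lem:hide} it suffices to prove hardness. Write $\lambda=\lambda(\bb)$, and let $k_b$ be the number of entries of $\bb$ equal to $b$. By Lemma~\ref{lem:pad}, we may ignore any entries that we wish.

(i) Every $\alpha\le1$ is trivially a lower bound, so we may assume that $\lambda$ exceeds a large absolute constant. Suppose first that the entries $b_i>\lambda/4$ contribute at least $1/2$ to the sum~\eqref{eq:lambda}. Each of them contributes at most $5^{-\lambda/4}$, so $k\ge5^{\lambda/4}/2$. Lemma~\ref{lem:log} then gives hardness $\Omega(\lambda)$.

Otherwise, since $\sum_{b\ge1}2^{-b-1}=1/2$, some $b\le\lambda/4$ satisfies
\[k_b(1+\lambda/b)^{-b}\ge2^{-b-1}\ge4^{-b}.\]
Then $\rho(k_b,b)\ge(b+\lambda)/4-b\ge\lambda/16$. In particular $k_b\ge9$, and Theorem~\ref{thm:const} gives hardness $\Omega(\lambda)$.

(ii) Let $\beta=\lceil\ln^3k\rceil$. Form one group of entries for each value $b\le\beta$, and one more group for all larger values. Some group contributes at least $1/(\beta+1)$ to~\eqref{eq:lambda}.

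If it is the last group, then $k(1+\lambda/\beta)^{-\beta}\ge1/(\beta+1)$. So $\lambda\le\rho((\beta+1)k,\beta)=(1+o(1))\ln k$, and Lemma~\ref{lem:log} gives the claim.

Otherwise $k_b\ge x/(\beta+1)$ for some entry $b$, where $x=(1+\lambda/b)^b$. Note that $\rho(x,b)=\lambda$. Since $\lambda\ge\ln k$, we have $\ln x\ge\min\{b,\ln k\}\cdot\ln2$. By assumption, both $b$ and $\ln x$ therefore grow faster than $\ln\ln k$. In particular $k_b\to\infty$, and $k_b/\ln^{20}k_b\ge x/\ln^{24}k$ for large $k$. Theorem~\ref{thm:sharp} and inequality~\eqref{eq:rho} give hardness at least
\[(1-o(1))\,\rho(x/\ln^{24}k,\,b)\ \ge\ (1-o(1))\,(\ln k)^{-24/b}\Bigl(1-\frac{24\ln\ln k}{\ln x}\Bigr)\lambda\ =\ (1-o(1))\,\lambda.\qedhere\]
\end{proof}

\appendix
\section{Storing the Prices with Few Bits}\label{app}

Theorem~\ref{thm:upper} counts variables, while Theorem~\ref{thm:lower} counts bits. We check here that the prices need only low precision.

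Let $\Delta$ be the exact increment in Line~\ref{line:price}. Since $\Delta\ge(\gamma/b_v)y_v$ and $\gamma\ge1$, the new price is at most $(1+b_v)\Delta$. Rounding it up to $O(\log(b_v/\eps))$ significant bits therefore adds at most $\eps\Delta$.

With this rounding, Lemma~\ref{lem:prices} holds with $(1+\eps)^2$ in place of $1+\eps$. In the proof of Lemma~\ref{lem:kept}, the formula for $b_vy_v$ becomes a lower bound, which is the direction used there. The conclusion of that lemma is unchanged because $(1+\eps)^2\le2$. So the ratio grows by a factor of at most $1+\eps$.

A non-zero price lies between $\gamma\theta_v/b_v$ times the smallest accepted weight and $1+2\gamma(1+\eps)$ times the largest one. Hence, for a fixed profile and values of $f$ with $O(\log n)$ bits, every variable fits in $O(\log n)$ bits.

\end{document}
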